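# The maximal valence of harmonic polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the largest possible number of zeros of a harmonic polynomial $p(z)+\overline{q(z)}$ with $\deg p=n>\deg q=m\ge1$ is exactly
$$mn+2n-m-\gcd(m,n).$$
This solves the valence problem of Sheil-Small and Wilmshurst for all degrees and implies the conjecture of Lee, Lerario and Lundberg. For rational functions of degrees $n>m$ we show that the maximum is exactly $2mn+3(n-m)-2$. We also show that the bound of Bergweiler and Eremenko for the equation $p(z)\log|z|+q(z)=0$ is attained for all degrees. The upper bounds use the immersed Thom conjecture, proved by Fintushel and Stern. The extremal examples are elementary.

## 1. Introduction

Let $n>m\ge1$. Denote by $H(n,m)$ the largest number of distinct zeros of $p(z)+\overline{q(z)}$, where $p$ and $q$ are complex polynomials of degrees $n$ and $m$. Sheil-Small [S] posed the problem of determining $H(n,m)$.

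### Previous results

Wilmshurst [W] proved that $H(n,m)\le n^2$, with equality for $m=n-1$ (see also [BHS]). He conjectured that
$$H(n,m)=3n-2+m(m-1).$$
For $m=1$, Khavinson and Świątek [KS] proved the upper bound $3n-2$ using Fatou's theorem on attracting fixed points, and Geyer [G] proved that it is attained. Lee, Lerario and Lundberg [LLL] disproved the conjecture for $m=n-3$ and large $n$; further counterexamples appear in [HLLM, LS]. In its place, it was conjectured in [LLL] that
$$H(n,m)\le 2m(n-1)+n. \tag{1}$$

The best general lower bounds were $m^2+m+n$, due to Khavinson, Lee and Saez [KLS], and $\lceil n\sqrt m\,\rceil$, due to Lundberg [L]. The best general upper bound was
$$H(n,m)\le\min\{n^2,\ (4m+1)n-5m\}.$$
The second entry is a recent theorem of Lundberg, Rosen and Zhang [LRZ]. It holds for all polynomials in $z,\bar z$ of bidegree $(n,m)$ with finitely many zeros.

### New results

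**Theorem 1.** *For all $n>m\ge1$,*
$$H(n,m)=mn+2n-m-\gcd(m,n).$$
*The maximum is attained by*
$$\operatorname{Im}\big((z-1)^m\big)+\varepsilon\prod_{j=1}^n(z-j\eta),$$
*where $\eta>0$ is sufficiently small and $\varepsilon>0$ is sufficiently small in terms of $\eta$.*

Throughout, $d=\gcd(m,n)$. The right side of (1) exceeds $H(n,m)$ by $(n-1)(m-1)+d-1$. So (1) is true, and it is strict unless $m=1$. Also, $H(n,m)$ exceeds Wilmshurst's value by $(m-1)(n-m-1)-(d-1)$. So his conjecture holds exactly when $m=1$, $m=n-1$, or $(n,m)=(4,2)$.

**Theorem 2.** *Let $n>m\ge1$. The largest number of distinct solutions in $\hat{\mathbb C}$ of $f(z)=\overline{g(z)}$, where $f$ and $g$ are rational functions of degrees $n$ and $m$, is exactly*
$$2mn+3(n-m)-2.$$

For $m=1$ this is the bound $5n-5$ of Khavinson and Neumann [KN], which is attained by Rhie's gravitational lenses [R]. In general it is smaller than $(4m+1)n-5m$ by $2(n-1)(m-1)$.

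Our starting point was the paper [BE] of Bergweiler and Eremenko on the scope of the Khavinson–Świątek method. They showed that if $p$ and $q$ are coprime polynomials of degrees $m$ and $n$, not both constant, then
$$p(z)\log|z|+q(z)=0 \tag{2}$$
has at most $3\max\{m,n\}+2m$ solutions. They proved that this is sharp when $m=0$, $n\le m$, $n=2m$ or $n=3m$. We settle the remaining cases.

**Theorem 3.** *For all $n>m\ge1$ there are coprime polynomials $p$ and $q$, of degrees $m$ and $n$, for which (2) has $3n+2m$ solutions.*

### The method

Fatou's theorem applies when the equation can be solved for $\bar z$. Lundberg, Rosen and Zhang replaced it by a topological argument. They map a smooth curve of bidegree $(n,m)$ into the symmetric square of the sphere, which is $\mathbb{CP}^2$, and apply the Thom conjecture proved by Kronheimer and Mrowka [KM]. We use their map and add two ideas.

First, we work with the nodal rational curve $z\mapsto(f(z),g(z))$. Its nodes become *negative* double points in $\mathbb{CP}^2$, and these do not enter the immersed form of the Thom conjecture. This gives the upper bound in Theorem 2.

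Second, for polynomials we do not close up the plane by a point at infinity. We instead glue a large disc to a reflected copy of itself. This raises the degree of the resulting sphere from $n-m$ to $n$ and gives the upper bound in Theorem 1.

## 2. The topological input

A *double point* of a smooth immersion $\Phi$ of an oriented surface into $\mathbb{CP}^2$ is an unordered pair $\{s,t\}$ of distinct points with $\Phi(s)=\Phi(t)$. The immersion is *self-transverse* if the two tangent planes are transverse at every double point. In that case each double point has a sign. In oriented local coordinates it is the sign of the Jacobian of $(s,t)\mapsto\Phi(s)-\Phi(t)$. We give $\mathbb{CP}^2$ its complex orientation.

**Theorem A** (immersed Thom conjecture; Fintushel and Stern [FS]). *Let $\Phi:S^2\to\mathbb{CP}^2$ be a smooth self-transverse immersion representing $k\ge1$ times the class of a line. Then $\Phi$ has at least $(k-1)(k-2)/2$ positive double points.*

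There is no restriction on the number of negative double points. Since this is essential for us, we recall how Theorem A follows from the theorem of Morgan, Szabó and Taubes [MST]: *a smooth connected complex curve of nonnegative self-intersection in a compact Kähler surface has the least genus among smoothly embedded closed connected oriented surfaces in its homology class.*

After a small perturbation, different double points have different images. Resolve each positive double point by a handle. At a negative double point, choose an oriented chart in which the two sheets are the coordinate axes of $\mathbb C^2$, exactly one of them with its complex orientation, and blow up. The sheets separate and meet the exceptional sphere with opposite signs, so the homology class acquires no exceptional component.

The result is an embedded surface in a blow-up of $\mathbb{CP}^2$, whose genus is the number of positive double points. It is homologous to a smooth plane curve of degree $k$ that misses the blown-up points. That curve has genus $(k-1)(k-2)/2$, and Theorem A follows.

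## 3. General position

We study the equation
$$f(z)=\overline{g(z)},\qquad z\in X, \tag{3}$$
in two cases.

* In the *polynomial case*, $X=\mathbb C$ and $\mathcal M$ is the manifold of pairs $(f,g)$ of polynomials of degrees $n$ and $m$. For Theorem 1, take $f=p$ and $g=-q$.
* In the *rational case*, $X=\hat{\mathbb C}$ and $\mathcal M$ is the manifold of pairs of rational functions of degrees $n$ and $m$.

At $\infty$, in the source or the target, derivatives are taken in the coordinate $1/z$. We write $f^*(z)=\overline{f(\bar z)}$. A solution of a square system of real equations is *nondegenerate* if the Jacobian does not vanish there. Nondegenerate solutions persist under $C^1$-small perturbations.

An unordered pair $\{z,w\}$ of distinct points of $X$ is called

* a *node* if $f(z)=f(w)$ and $g(z)=g(w)$;
* a *2-cycle* if $f(z)=\overline{g(w)}$ and $f(w)=\overline{g(z)}$.

The nodes and the 2-cycles are the off-diagonal zeros of the maps
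$$F_1(z,w)=\big(f(z)-f(w),\ \overline{g(z)}-\overline{g(w)}\big),$$
$$F_2(z,w)=\big(f(z)-\overline{g(w)},\ \overline{g(z)}-f(w)\big),$$
respectively. Conjugating the second component makes $F_1$ holomorphic in $(z,w)$ and $F_2$ holomorphic in $(z,\bar w)$. Each conjugation of one coordinate reverses orientation, so the real Jacobians are
$$
\begin{aligned}
J_{F_1}&=-\big|f'(z)g'(w)-f'(w)g'(z)\big|^2,\\
J_{F_2}&=+\big|f'(z)\overline{f'(w)}-g'(z)\overline{g'(w)}\big|^2.
\end{aligned} \tag{4}
$$

We call $(f,g)\in\mathcal M$ *generic* if the following hold.

* **(G1)** $f$ and $g$ have no common critical point in $X$.
* **(G2)** Every solution of (3) is nondegenerate, that is, $|f'|\ne|g'|$ there.
* **(G3)** $f$ takes different values at different solutions of (3).
* **(G4)** $J_{F_1}\ne0$ at every node, and $J_{F_2}\ne0$ at every 2-cycle.

**Lemma 1.** *For every $(f,g)\in\mathcal M$ the set*
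$$Z=\{(z,\zeta)\in X^2:\ f(z)=g^*(\zeta),\ g(z)=f^*(\zeta)\}$$
*is finite. In particular, (3) has finitely many solutions.*

*Proof.* The maps $(f,g)$ and $(g^*,f^*)$ parametrize irreducible curves in $\hat{\mathbb C}^2$ and have finite fibres. If $Z$ were infinite, the two curves would coincide. But the ratio of the degrees of the two coordinate projections is $n/m$ for the first curve and $m/n$ for the second. Finally, each solution $z$ of (3) gives the point $(z,\bar z)\in Z$. ∎

**Lemma 2.** *If (3) has $N$ solutions for some pair in $\mathcal M$, then it has at least $N$ solutions for some generic pair.*

Reductions of this kind are standard; compare [KS, BE, LRZ].

*Proof.* We first obtain $N$ nondegenerate solutions. In the rational case, precompose $f$ and $g$ with a Möbius map and postcompose both with a real Möbius map, so that the solutions $z_1,\dots,z_N$ and the values $f(z_j)$ are finite. In both cases, choose disjoint small closed discs $U_j$ centred at the $z_j$, near which $h=f-\bar g$ is harmonic.

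By the theorems of Sard and Fubini there is a $\theta$ such that $\pm te^{i\theta}$ are regular values of $h$ on these discs for almost all $t>0$. The real harmonic function $\operatorname{Im}(e^{-i\theta}h)$ vanishes at $z_j$, and therefore along an arc in $U_j$ starting at $z_j$. On this arc $e^{-i\theta}h$ is real and vanishes only at $z_j$. So it takes all sufficiently small values of one sign.

Hence we can choose a small $c=te^{i\theta}$ such that $c$ and $-c$ are regular values and each $U_j$ contains a preimage of at least one of them. The numbers of preimages of $c$ and of $-c$ in $U_j$ are both congruent modulo 2 to the winding number of $h|_{\partial U_j}$ about $0$. Their sum is thus even and positive. Summing over $j$, we see that one of the pairs $(f\pm c,g)$ has at least $N$ nondegenerate solutions. So do all nearby pairs.

It remains to show that almost every pair is generic. Condition (G1) fails only on a proper algebraic subset of $\mathcal M$. For $z\ne w$, the evaluation map
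$$\mathcal M\to X^4,\qquad(f,g)\mapsto\big(f(z),f(w),g(z),g(w)\big),$$
is a submersion. Indeed, in coordinates in which all these points and values are finite, one can add small polynomials of degree at most 1 to the numerators of $f$ and $g$. The parametric transversality theorem now gives (G2) and (G4) for almost every pair. It also gives (G3), because the condition
$$f(z)=\overline{g(z)}=f(w)=\overline{g(w)}$$
has real codimension 6, while $(z,w)$ ranges over a manifold of real dimension 4. ∎

For a generic pair, let $N$ be the number of solutions of (3), $\delta$ the number of nodes, and $\nu$ the number of 2-cycles.

**Lemma 3.** *In the rational case, $N+2\nu\le n^2+m^2$. In the polynomial case,*
$$N+2\nu\le n^2\qquad\text{and}\qquad 2\delta\le(n-1)(m-1)-(d-1).$$

*Proof.* Putting $\zeta=\bar w$ shows that $N+2\nu=|Z|$. In the rational case, $Z$ is the intersection of curves of bidegrees $(n,m)$ and $(m,n)$ in $\hat{\mathbb C}^2$. In the polynomial case it is the intersection of two affine plane curves of degree $n$. Since $Z$ is finite, Bézout's theorem gives the bounds on $N+2\nu$.

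Now let $f$ and $g$ be polynomials. If $m=1$ there are no nodes. If $m\ge2$, consider the plane curves
$$\frac{f(z)-f(w)}{z-w}=0,\qquad\frac{g(z)-g(w)}{z-w}=0,$$
of degrees $n-1$ and $m-1$. By (G1) they do not meet on the diagonal. Their affine intersection points are therefore the ordered nodes, and these are isolated by (G4). So the curves have no common component.

Their leading forms are multiples of $(z^n-w^n)/(z-w)$ and $(z^m-w^m)/(z-w)$. Hence they also meet at the $d-1$ points at infinity with $(w/z)^d=1$ and $w/z\ne1$. Bézout's theorem gives $2\delta+d-1\le(n-1)(m-1)$. ∎

## 4. The upper bounds

By Lemma 2 we may assume that $(f,g)$ is generic. The map
$$\sigma(a,b)=[1:a+b:ab]$$
extends to a holomorphic map $\hat{\mathbb C}^2\to\mathbb{CP}^2$. Two points have the same image exactly when they agree as unordered pairs. The map is locally biholomorphic where $a\ne b$, and it takes each sphere $\{a\}\times\hat{\mathbb C}$ or $\hat{\mathbb C}\times\{b\}$ isomorphically onto a line.

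**Lemma 4.** *The map $\Phi=\sigma(f,\bar g):X\to\mathbb{CP}^2$ is a self-transverse immersion. Its negative double points are the nodes, and its positive double points are the 2-cycles.*

*Proof.* Where $f\ne\bar g$, the map $\sigma$ is a local diffeomorphism and $(f,\bar g)$ is an immersion by (G1). At a solution of (3) with $f$ finite, the coordinate $f+\bar g$ of $\Phi$ has Jacobian $|f'|^2-|g'|^2\ne0$ by (G2). At a common pole the same argument applies to $1/f$ and $1/g$. So $\Phi$ is an immersion.

The double points are exactly the nodes and the 2-cycles. At a double point $\{z,w\}$ we have $f(z)\ne\overline{g(z)}$, since otherwise (G3) would fail. Thus $(a,b)$, near $(f(z),\overline{g(z)})$, are holomorphic local coordinates on $\mathbb{CP}^2$. In these coordinates the sheet through $z$ is $(f,\bar g)$. The sheet through $w$ is $(f,\bar g)$ for a node and $(\bar g,f)$ for a 2-cycle. The difference of the two sheets is $F_1$ or $F_2$, respectively. Now apply (4) and (G4). ∎

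### The rational case

The maps $f$ and $\bar g$ have topological degrees $n$ and $-m$, so $\Phi$ represents $n-m$ times the class of a line. Theorem A and Lemma 4 give
$$2\nu\ge(n-m-1)(n-m-2).$$
By Lemma 3,
$$N\le n^2+m^2-(n-m-1)(n-m-2)=2mn+3(n-m)-2.$$
This is the upper bound in Theorem 2.

### The polynomial case

**Proposition 5.** *For a generic pair of polynomials,*
$$\nu+\delta\ge\frac{(n-1)(n-2)}2.$$

*Proof.* We construct an immersed sphere of degree $n$ with exactly $\nu+\delta$ positive double points.

*Step 1: normalization.* Dividing $f$ and $g$ by the same positive constant changes neither the solutions, nor the nodes, nor the 2-cycles. Taking the constant large, we arrange the following for $\Omega=\{z:|f(z)|\le1\}$.

1. All finite critical values of $f$ have modulus less than 1. Hence $\Omega$ is a closed disc with analytic boundary.
2. All points belonging to nodes or 2-cycles lie in the interior of $\Omega$.
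3. $|g|<1$ on $\Omega$. This holds on $\partial\Omega$ because $m<n$, and then on $\Omega$ by the maximum principle.

*Step 2: doubling.* Let $S$ be the Schottky double of $\Omega$. It consists of two copies $\Omega_+$ and $\Omega_-$ of $\Omega$ glued along their boundaries, where $\Omega_-$ carries the conjugate complex structure. It is a Riemann surface of genus zero. Define
$$
u=\begin{cases}f&\text{on }\Omega_+,\\ 1/\bar f&\text{on }\Omega_-,\end{cases}
\qquad\qquad v=\bar g\ \text{ on both }\Omega_+\text{ and }\Omega_-.
$$
By Schwarz reflection, $u:S\to\hat{\mathbb C}$ is holomorphic of degree $n$. The function $v$ is continuous and satisfies $|v|<1$. It is antiholomorphic in the interior of $\Omega_+$ and *holomorphic* in the interior of $\Omega_-$.

Consider $\sigma(u,v)$ away from the seam $|u|=1$. In the interior of $\Omega_+$ it equals $\Phi$. By Lemma 4 it has $\nu$ positive and $\delta$ negative double points there.

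In the interior of $\Omega_-$ we have $|u|>1>|v|$, and $\sigma$ is a holomorphic embedding of $\{|a|>1\}\times\{|b|<1\}$. The map $(u,v)=(1/\bar f,\bar g)$ is $(f,g)$ followed by a diffeomorphism of $\hat{\mathbb C}^2$. By (G1) and (G4) it is a self-transverse immersion whose double points are the $\delta$ nodes. Since it is holomorphic on $\Omega_-$, these double points are *positive*.

The images of the two interiors are disjoint, because the pair $\{u,v\}$ contains an element of modulus greater than 1 on one of them and not on the other.

*Step 3: smoothing the seam.* Choose $0<r<1$ greater than $\max_S|v|$, the moduli of the finite critical values of $f$, and the values of $|f|$ at all points of nodes and 2-cycles. Put
$$K=\{s\in S:\ r\le|u(s)|\le1/r\},$$
$$K'=\{(s,t)\in K^2:\ s\ne t,\ u(s)=u(t)\}.$$
The set $K'$ is compact, because $u$ has no critical point in $K$. Also $v(s)\ne v(t)$ on $K'$. Indeed, two points with the same value of $u$ lie in the same copy of $\Omega$, and $K$ contains no point of a node.

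The function $v$ is smooth off the seam. By uniform approximation we can therefore choose a smooth function $\tilde v:S\to\mathbb C$ such that
$$\tilde v=v\ \text{ outside }K,\qquad|\tilde v|<r\ \text{ on }S,\qquad\tilde v(s)\ne\tilde v(t)\ \text{ for }(s,t)\in K'.$$
Put $\Psi=\sigma(u,\tilde v)$. On $K$ we have $u\ne\tilde v$ and $u$ is a local diffeomorphism, so $\Psi$ is an immersion there.

Suppose that $s\in K$, $t\in S$ and $\Psi(s)=\Psi(t)$. Since $|u(s)|\ge r>|\tilde v(t)|$, we must have $u(s)=u(t)$ and $\tilde v(s)=\tilde v(t)$. Then $t\in K$, and the choice of $\tilde v$ forces $t=s$.

Thus $\Psi$ is a smooth self-transverse immersion of the sphere $S$, and its double points are those found in Step 2. Exactly $\nu+\delta$ of them are positive.

*Step 4: the degree.* The maps $\sigma(u,\lambda\tilde v)$, $0\le\lambda\le1$, form a homotopy between $[1:u:0]$ and $\Psi$. So $\Psi$ represents $n$ times the class of a line, and Theorem A gives the result. ∎

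Combining Proposition 5 with Lemma 3, we obtain
$$N\le n^2-2\nu\le 3n-2+2\delta\le mn+2n-m-d. \tag{5}$$
This is the upper bound in Theorem 1.

**Remark.** By the argument principle, $N=n+2N^-$, where $N^-$ counts the solutions with $|f'|<|g'|$. These are the attracting fixed points of the correspondence $z\mapsto w$ defined by $f(z)=\overline{g(w)}$. The inequality $N\le3n-2+2\delta$ says that
$$N^-\le(n-1)+\delta.$$
So there is at most one attracting fixed point for each critical point of $f$, plus one for each node. For $m=1$ there are no nodes, and this is the count that Khavinson and Świątek obtained from Fatou's theorem.

## 5. Extremal harmonic polynomials

The construction combines two pencils of lines, as in Wilmshurst's example [W], with a small holomorphic perturbation of a real harmonic polynomial, as in [L]. Put
$$A(z)=\prod_{j=1}^n(z-j\eta),\qquad B(z)=(z-1)^m,\qquad h=\operatorname{Im}B+\varepsilon A.$$
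Then $h=p+\bar q$, where $q=B/(2i)$ has degree $m$ and $p=q+\varepsilon A$ has degree $n$. For $\varepsilon>0$ the zeros of $h$ are the solutions of
$$\operatorname{Im}A=0,\qquad\operatorname{Im}B+\varepsilon\operatorname{Re}A=0. \tag{6}$$
We fix a sufficiently small $\eta\in(0,1/n)$ and then take $\varepsilon$ sufficiently small. We find four families of zeros.

**(a) Crossings of lines.** The set $\operatorname{Im}z^n=0$ consists of the real axis and the lines through $0$ at angles $\pi j/n$, $1\le j\le n-1$. The set $\operatorname{Im}B=0$ consists of the real axis and the lines through $1$ at angles $\pi l/m$, $1\le l\le m-1$. Exactly $d-1$ pairs $(j,l)$ give parallel lines.

Hence for $\eta=\varepsilon=0$ the set $E$ of non-real solutions of (6) has $(n-1)(m-1)-(d-1)$ elements. They are nondegenerate, so they persist for small $\eta$ and $\varepsilon$.

**(b) Zeros of $A$.** The $n$ real points $\eta,2\eta,\dots,n\eta$ solve (6).

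**(c) Critical points of $A$.** Write $\operatorname{Im}A(x+iy)=y\,a(x,y)$, where $a$ is a real polynomial with $a(x,0)=A'(x)$. Every solution of
$$a=0,\qquad\operatorname{Im}B+\varepsilon\operatorname{Re}A=0$$
solves (6). The polynomial $A'$ has $n-1$ simple real zeros $x_0$, lying strictly between the zeros of $A$. For $\varepsilon=0$, each point $(x_0,0)$ solves the last system, with Jacobian $A''(x_0)B'(x_0)\ne0$. This gives $n-1$ further zeros of $h$ for small $\varepsilon$.

**(d) Distant zeros.** Fix $\rho>1$, independently of $\eta$, such that $E\subset\{|z|<\rho\}$. Then $\operatorname{Im}B(\rho e^{\pi ij/n})\ne0$ for $1\le j\le n-1$. The function
$$\psi(z)=z\prod_{j=1}^n(1-j\eta/z)^{1/n}$$
satisfies $\psi^n=A$, and $\psi(z)-z\to0$ uniformly on $|z|\ge1/2$ as $\eta\to0$. For small $\eta$ it therefore has an inverse on $\{|w|\ge1\}$ that is uniformly close to the identity. The arcs
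$$\gamma_j(t)=\psi^{-1}(te^{\pi ij/n}),\qquad t\ge\rho,\quad1\le j\le n-1,$$
are disjoint, lie in the open upper half-plane, and stay away from the zeros in (a)–(c). Moreover,
$$A(\gamma_j(t))=(-1)^jt^n,\qquad\operatorname{Im}B(\gamma_j(\rho))\ne0.$$

For small $\varepsilon$, the function $|\operatorname{Im}B|-\varepsilon|A|$ is positive at $\gamma_j(\rho)$. It is negative far out on $\gamma_j$, because $m<n$. So it vanishes at some point $z$ of $\gamma_j$. At $z$ and $\bar z$, the polynomial $A$ has the same real value, while $\operatorname{Im}B$ has opposite values. Hence one of $z,\bar z$ solves (6). This gives $n-1$ more zeros.

Altogether, $h$ has at least
$$(n-1)(m-1)-(d-1)+n+(n-1)+(n-1)=mn+2n-m-d$$
distinct zeros. Together with (5), this proves Theorem 1. ∎

For $m=1$ this is an elementary proof that $3n-2$ is attained. We will use that case in the following form.

**Lemma 6.** *For every $k\ge2$ and $c\ne0$ there is a polynomial $P$ of degree $k$ with leading coefficient $c$ such that $P(\xi)-\bar\xi$ has $3k-2$ nondegenerate zeros.*

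*Proof.* Theorem 1 and Lemma 2, applied with degrees $(k,1)$, give such a polynomial with some leading coefficient. Replacing $P(\xi)$ by $P(\lambda\xi)/\bar\lambda$ multiplies that coefficient by $\lambda^k/\bar\lambda$, which takes every nonzero value. ∎

## 6. Extremal rational functions

We now complete the proof of Theorem 2. Put
$$k=n-m,\qquad g(z)=iz^m,\qquad W(z)=(z-1)^{n+m}.$$
By division with remainder, write $W=U-gV$ with $\deg U<m$ and $\deg V=n$.

Below we choose a constant $c$ with $|c|=1$ and polynomials $D=D_\varepsilon$ of degree $k$ such that $D\to c(z+1)^k$ as $\varepsilon\to0^+$. Define
$$f=g+\frac{\varepsilon W}{D+\varepsilon V}=\frac{gD+\varepsilon U}{D+\varepsilon V}.$$
The second expression shows that $\deg f\le n$. For small $\varepsilon$, the denominator has degree $n$ and does not vanish at $1$, the only zero of $W$. So the first expression shows that $f$ has $n$ finite poles, counted with multiplicity. Hence $\deg f=n$.

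**Solutions away from $-1$.** Put $A_\varepsilon=W/(D+\varepsilon V)$. Equation (3) becomes
$$\operatorname{Re}A_\varepsilon=0,\qquad2\operatorname{Re}z^m+\varepsilon\operatorname{Im}A_\varepsilon=0.$$
On compact subsets of $\mathbb C\setminus\{-1\}$ this system converges in $C^1$ to
$$\operatorname{Re}A_0=0,\qquad2\operatorname{Re}z^m=0,\qquad\text{where }A_0=\frac{(z-1)^{n+m}}{c\,(z+1)^k}. \tag{7}$$
The set $\operatorname{Re}z^m=0$ consists of $m$ lines $z=te^{i\theta}$, $t\in\mathbb R$, with $0<\theta<\pi$. Along each of them,
$$\frac{d}{dt}\arg(z-1)=-\frac{\sin\theta}{|z-1|^2}<0,\qquad\frac{d}{dt}\arg(z+1)=\frac{\sin\theta}{|z+1|^2}>0,$$
and the total changes of these arguments are $-\pi$ and $\pi$. Thus $\arg A_0$ has negative derivative and decreases by $(n+m+k)\pi=2n\pi$.

For all but finitely many $c$ on the unit circle, $\operatorname{Re}A_0$ therefore has $2n$ simple zeros on each line, none at the origin. Fix such a $c$. Then (7) has $2mn$ nondegenerate solutions, and they persist for small $\varepsilon$.

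**Solutions near $-1$.** Put $b=\overline{g(-1)}$, and note that $b\ne g(-1)$. We choose $D$ so that $3k-2$ further solutions tend to $-1$.

If $k=1$, take $D=c(z+1)$ and substitute $z=-1+\varepsilon\xi$. Then $f-\bar g$ converges to the Möbius function
$$g(-1)-b+\frac{W(-1)}{c\xi+V(-1)},$$
locally in $C^1$ away from its pole. This function has a finite simple zero, which gives the one solution required.

If $k\ge2$, put $Y=V+W/(g-b)$. This function is holomorphic near $-1$, and
$$f-b=(g-b)\,\frac{D+\varepsilon Y}{D+\varepsilon V}.$$
Let $Y_1$ be its first-order Taylor polynomial at $-1$, and let $P$ be a polynomial of degree $k$ with leading coefficient $c$. For small $\tau>0$ set
$$\varepsilon=\tau^{k-1},\qquad D(z)=\tau^kP\Big(\frac{z+1}\tau\Big)-\varepsilon Y_1(z).$$
Then $D\to c(z+1)^k$, as required. For $z=-1+\tau\xi$ with $\xi$ bounded,
$$D+\varepsilon Y=\tau^k\big(P(\xi)+O(\tau)\big),\qquad D+\varepsilon V=-\tau^{k-1}\Big(\frac{W(-1)}{g(-1)-b}+O(\tau)\Big).$$
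Consequently
$$\frac{f(z)-\overline{g(z)}}\tau\longrightarrow-\frac{(g(-1)-b)^2}{W(-1)}\,P(\xi)-\overline{g'(-1)}\,\bar\xi.$$
The convergence is locally uniform in $\xi$, and hence locally $C^1$, since the functions are harmonic. Both constants in the limit are nonzero and independent of $P$. By Lemma 6 we can choose $P$ so that the limit has $3k-2$ nondegenerate zeros. These persist for small $\tau$.

In all cases (3) has at least $2mn+3k-2$ solutions. This proves Theorem 2. ∎

## 7. The Bergweiler–Eremenko equation

*Proof of Theorem 3.* Let
$$T(z)=\sum_{j=0}^m\binom nj(z-1)^j$$
be the Taylor polynomial of degree $m$ of $z^n$ at $1$. Then $T(1)=1$ and $T(0)=(-1)^m\binom{n-1}m\ne0$.

The function $G_0=1-z^n/T$ has a zero of order $m+1$ at $1$, and
$$G_0'=-\frac{z^{n-1}(nT-zT')}{T^2}.$$
The polynomial $nT-zT'$ has degree $m$, so it is a constant multiple of $(z-1)^m$. Since $G_0(0)=1$, the other $n-m-1$ zeros of $G_0$ are nonzero and simple.

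By Lemma 6 there is a polynomial
$$P(\xi)=\binom n{m+1}\xi^{m+1}+P_0(\xi),\qquad\deg P_0\le m,$$
such that $P(\xi)-\xi-\bar\xi$ has $3m+1$ nondegenerate zeros. For small $\tau>0$ put
$$D(z)=T(z)-\tau^{m+1}P_0\Big(\frac{z-1}\tau\Big),$$
and consider the equation
$$\tau^m\log|z|^2+1-\frac{z^n}{D(z)}=0. \tag{8}$$
As $\tau\to0$ we have $D\to T$, so $\deg D=m$ and $D(0)\ne0$. Thus (8) is equation (2) for the coprime polynomials $p=2\tau^mD$ and $q=D-z^n$, of degrees $m$ and $n$. We find three disjoint families of solutions.

*Near $1$.* Substitute $z=1+\tau\xi$ and divide (8) by $\tau^{m+1}$. The left side converges locally in $C^1$ to $\xi+\bar\xi-P(\xi)$. This gives $3m+1$ solutions.

*Near the simple zeros of $G_0$.* There the left side of (8) converges in $C^1$ to $G_0$. This gives $n-m-1$ solutions.

*Near $0$.* On a fixed small disc write $z^n/D=\phi_\tau^{\,n}$, where $\phi_\tau$ is a conformal coordinate that vanishes at $0$ and converges to a conformal coordinate as $\tau\to0$. Fix a small $t_0\in(0,1)$. On each of the $2n$ arcs
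$$\phi_\tau(z)=te^{\pi ij/n},\qquad0<t\le t_0,\quad0\le j<2n,$$
the left side of (8) is real. It tends to $-\infty$ as $t\to0$, and it is positive at $t=t_0$ when $\tau$ is small. This gives $2n$ solutions.

The total is $(3m+1)+(n-m-1)+2n=3n+2m$. By the upper bound in [BE] there are no others. ∎
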